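\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\S}{\mathbb S}
\newcommand{\Hy}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\Po}{\mathcal P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathscr M}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}

\title{On minimizing $W^{s,n/s}$-maps between spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $n=2,3$ and $s\in[\frac n4,1)$ the least $W^{s,n/s}$-energy of a map $\S^n\to\S^n$ of degree $d$ is $|d|$ times the energy of the identity. This gives the best constant in the degree estimate of Bourgain, Brezis and Mironescu. In contrast with the circle, there is no minimizer when $|d|\ge2$. The same formula and nonexistence result hold for $n\ge4$ when $s$ is close to $1$, depending on $n$ and $d$.

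For all $n\ge2$ and $s\in[\frac n{2n+2},1)$ the degree one minimizers are exactly the M\"obius maps of degree one, and they are quantitatively stable. This answers an existence question of Mironescu in this range.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $1\le n<p<\infty$ and $s=\frac np$. For $u\colon\S^n\to\R^{n+1}$ set
\[
E_p(u):=\int_{\S^n}\int_{\S^n}\frac{|u(x)-u(y)|^p}{|x-y|^{2n}}\dd x\dd y,
\]
with Euclidean distances and surface measure. This is the $p$-th power of the $W^{s,p}$-seminorm, and it is unchanged by conformal transformations of the domain. A map $u\in W^{s,p}(\S^n,\S^n)$ has a degree \cite{BN}, and Bourgain, Brezis and Mironescu \cite[Theorem 0.6]{BBM05} proved that
\begin{equation}\label{eq:BBM}
|\deg u|\le C_{n,p}\,E_p(u).
\end{equation}
Write $\#_pd$ for the infimum of $E_p$ over the maps in $W^{s,p}(\S^n,\S^n)$ of degree $d$. We study three questions.
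\begin{itemize}
\item What is $\#_pd$, and what is the best constant in \eqref{eq:BBM}?
\item For which $d$ is $\#_pd$ attained? For $d=1$ this was asked by Mironescu \cite{M07}.
\item Which maps attain it?
\end{itemize}
For $n=1$ see \cite[Open Problems 23 and 24]{BM}. Martino, Mazowiecka and Schikorra recently gave the following answer on the circle.

\begin{theorem}[\cite{MMS2}]\label{th:circle}
Let $n=1$ and $1<p\le4$. Then $\#_pd=|d|E_p(\id)$. For $d\ne0$ the minimizers are the Blaschke products of degree $|d|$, conjugated if $d<0$.
\end{theorem}

They also showed that the identity of $\S^1$ is not minimizing for $p>8$ \cite{MMS1}, so some bound on $p$ is to be expected in every dimension.

For $n\ge2$ much less is known. There is no Hilbertian exponent to start from, and the degree is no longer a quadratic form. Mazowiecka and Schikorra proved that the degrees for which $\#_pd$ is attained generate $\mathbb Z$ \cite{MS1}, and studied the dependence on $s$ \cite{MS2}. To our knowledge, no value $\#_pd$ with $d\neq0$ and no nonconstant minimizer had been identified for any $n\ge2$ and $p>n$.

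\begin{definition}[M\"obius maps]
We denote by $\M$ the group of maps $\S^n\to\S^n$ generated by the inversions in spheres and hyperplanes orthogonal to $\S^n$. Its elements have degree $\pm1$.
\end{definition}

Our main result answers all three questions in the range $p\le4$ of Theorem~\ref{th:circle}, in the remaining dimensions in which this range is not empty.

\begin{theorem}\label{th:main}
Let $n\in\{2,3\}$ and $n<p\le4$. If $u\in W^{s,p}(\S^n,\S^n)$ has degree $d$, then
\[
E_p(u)\ge|d|\,E_p(\id)=|d|\,|\S^n|\,2^{p-n}\pi^{n/2}\,
\frac{\Gamma\left(\frac{p-n}2\right)}{\Gamma\left(\frac p2\right)}.
\]
Equality holds if and only if $u$ is constant or $u\in\M$.
\end{theorem}

For instance, on $\S^2$ the sharp form of \eqref{eq:BBM} is
\[
|\deg u|\le\frac{p-2}{2^{p+1}\pi^2}\,E_p(u),\qquad 2<p\le4 .
\]

\begin{corollary}\label{co:main}
Let $n\in\{2,3\}$ and $n<p\le4$. Then $\#_pd=|d|E_p(\id)$ for every $d\in\mathbb Z$, and this infimum is attained if and only if $|d|\le1$.
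\end{corollary}

Thus Blaschke products have no counterpart here. This is notable on $\S^2$, where $(p-2)E_p$ tends to a multiple of the Dirichlet energy as $p\downarrow2$, and rational maps minimize the Dirichlet energy in every positive degree. In higher dimensions we obtain the same conclusion for $s$ near $1$.

\begin{theorem}\label{th:high}
Let $n\ge4$ and $|d|\ge2$. There is $\eps=\eps(n,d)>0$ such that, for $n<p<n+\eps$, we have $\#_pd=|d|E_p(\id)$ and this infimum is not attained.
\end{theorem}

We do not know whether $\eps$ can be chosen independent of $d$, so the best constant in \eqref{eq:BBM} remains open for $n\ge4$. In degree one we have an explicit range in every dimension, together with a stability estimate.

\begin{theorem}\label{th:stab}
Let $n\ge2$ and $n<p\le2n+2$. There is $c=c(n,p)>0$ such that every $u\in W^{s,p}(\S^n,\S^n)$ with $\deg u\ne0$ satisfies
\[
E_p(u)-E_p(\id)\ge c\inf_{m\in\M}E_p(u-m).
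\]
Moreover, $E_p(u)=E_p(\id)$ if and only if $u\in\M$. In particular $\#_p1$ is attained.
\end{theorem}

For local conformal energies, analogues of Corollary~\ref{co:main} and Theorem~\ref{th:stab} can be found in \cite{MMR} and \cite{GLZ}. There the sharp lower bound follows from a pointwise comparison of the energy density with the Jacobian, which is not available for $E_p$.

\subsection*{Outline}
Section~\ref{s:prelim} contains the facts we need about spherical harmonics and about harmonic extension to hyperbolic space.

For Theorem~\ref{th:main} we place a weighted Dirichlet integral of $|U|$ between the energy and the degree, where $U$ is the hyperbolic harmonic extension of $u$. A quadratic integral cannot by itself control a Jacobian in dimension $n+1\ge3$. The missing $n-1$ powers of the gradient are supplied by a sharp Schwarz--Pick lemma, proved in Section~\ref{s:schwarz}. This is in the spirit of the Jacobian estimate of Besson, Courtois and Gallot \cite{BCG} for the barycentric extension \cite{DE}. For other sharp Jacobian bounds for hyperbolic harmonic maps see \cite{ZK}.

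In Section~\ref{s:main} we bound $E_p$ from below by the weighted Dirichlet integral. We take two ideas from \cite{MMS2}: expanding $|a-b|^p$ in quadratic energies, and treating the terms of unfavorable sign by Dirichlet's principle. For $n\geq2$ each of these quadratic energies is infinite, and only suitable differences are finite.

Theorem~\ref{th:stab} is proved in Section~\ref{s:stab}. It uses Hersch's centering \cite{H}, convexity and a Poincar\'e inequality, a scheme known for the local energy, see \cite{LZ}. In Section~\ref{s:high} we run this scheme at $d$ centers at once. Combined with a minimum principle on the M\"obius group of the target, this gives Theorem~\ref{th:high}. No regularity theory for minimizers is needed.

\subsection*{Notation}
From now on $n\ge2$. We write $\sigma$ for normalized surface measure, and $\mathrm d\mu=|x-y|^{-2n}\dd x\dd y$. The measure $\mu$ is $\M$-invariant and has the same form in stereographic coordinates. We write $A\lesssim B$ if $A\le KB$ for a constant $K$ independent of the variables under consideration.

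\section{Preliminaries}\label{s:prelim}

We use freely that smooth maps are dense in $W^{s,p}(\S^n,\S^n)$ and in $W^{1,n}(\S^n,\S^n)$, and that the degree is continuous on these spaces, see \cite{BN} and \cite[Section 2]{MS1}. The upper bound for $\#_pd$ is a standard gluing argument.

\begin{lemma}\label{la:glue}
For all $p>n$ and $d\in\mathbb Z$ we have $\#_pd\le|d|E_p(\id)$.
\end{lemma}

\begin{proof}
We may assume $d\ge1$. Fix $b\in\S^n$. Take uniformly Lipschitz maps of degree one that equal $b$ near $b$ and equal the identity outside a shrinking cap about $b$. Their energies tend to $E_p(\id)$ by dominated convergence. Let $v$ be one of them. In stereographic coordinates with pole $b$, we have $v=b$ outside a ball $B\subset\R^n$. Let $u=v(\cdot-x_j)$ on disjoint balls $B_j=B+x_j$, $1\le j\le d$, and $u=b$ elsewhere. Then $\deg u=d$ and
\[
E_p(u)\le dE_p(v)+2^p\sum_{i\ne j}\mu(B_i\times B_j).
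\]
The last sum tends to zero as the points $x_j$ move apart.
\end{proof}

\subsection{Spherical harmonics}
Let $\Lambda_\ell=\ell(\ell+n-1)$, and let $G_\ell$ be the zonal (Gegenbauer) polynomial of degree $\ell$ for $\S^n$, normalized by $G_\ell(1)=1$. We recall some classical facts, see \cite{AH}. First,
\begin{equation}\label{eq:gegen}
\big((1-t^2)^{\frac n2}G_\ell'\big)'=-\Lambda_\ell(1-t^2)^{\frac n2-1}G_\ell .
\end{equation}
Second, for $\ell\ge1$, $H_\ell:=\frac n{\Lambda_\ell}G_\ell'$ is the normalized zonal polynomial of degree $\ell-1$ for $\S^{n+2}$. Hence $|H_\ell|\le H_\ell(1)=1$ on $[-1,1]$, and $H_\ell\to0$ pointwise on $(-1,1)$. Third, by the addition theorem there is a vector $Z_\ell$ of spherical harmonics of degree $\ell$ with
\[
Z_\ell(a)\cdot Z_\ell(b)=\tfrac n{\Lambda_\ell}G_\ell(a\cdot b).
\]
Differentiating in $b$ gives
\begin{equation}\label{eq:DZ}
DZ_\ell(b)^TZ_\ell(a)=H_\ell(a\cdot b)\,\big(a-(a\cdot b)b\big),
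\end{equation}
and differentiating in $a$ at $a=b$ shows that $Z_\ell$ is an isometric immersion. Define
\begin{equation}\label{eq:F}
F_\ell(a,b):=|a-b|^2-|Z_\ell(a)-Z_\ell(b)|^2=2\int_{a\cdot b}^1(1-H_\ell(t))\dd t .
\end{equation}
For fixed $\ell$ we have $0\le F_\ell(a,b)\lesssim|a-b|^4$.

\begin{lemma}[Expansion]\label{la:expansion}
Let $2<p\le4$. There are $\gamma_{p,\ell}\ge0$ such that
\[
|a-b|^p=\sum_{\ell\ge2}\gamma_{p,\ell}F_\ell(a,b)\qquad\text{for all }a,b\in\S^n.
\]
\end{lemma}

\begin{proof}
Since $0<\frac p2-1\le1$, the binomial series gives $(1-t)^{\frac p2-1}=\sum_{k\ge1}c_k(1-t^k)$ on $[-1,1]$, with $c_k\ge0$. The kernel $(a\cdot b)^k$ is positive semidefinite on $\S^{n+2}$, so $t^k$ is a convex combination of $H_1=1,H_2,\dots,H_{k+1}$. Thus $(1-t)^{\frac p2-1}$ is a sum of nonnegative multiples of the nonnegative functions $1-H_\ell$, $\ell\ge2$. Integrate from $a\cdot b$ to $1$.
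\end{proof}

Next consider the quadratic form
\[
\Q(v):=\iint|v(x)-v(y)|^2\,|x-y|^{p-2}\dd\mu .
\]

\begin{lemma}[Spectral gap]\label{la:gap}
Let $n<p\le2n+2$, and let $v_\ell$ be the component of degree $\ell$ of $v$. Then
\[
\Q(v)=\sum_{\ell\ge1}\lambda_\ell\|v_\ell\|_{L^2(\sigma)}^2,\qquad\lambda_\ell\ge\lambda_1=E_p(\id).
\]
If $n+2\le p\le n+3$, then $\lambda_\ell\ge(1+c)\lambda_1$ for all $\ell\ge2$, with $c=c(n)>0$.
\end{lemma}

\begin{proof}
Let $k(t)=(2-2t)^{\frac p2-n-1}$, which is nondecreasing. The Funk--Hecke formula, applied to truncations of $k$, gives the expansion with
\[
\lambda_\ell=K_n\int_{-1}^1(1-G_\ell)\,k\,(1-t^2)^{\frac n2-1}\dd t,\qquad K_n>0.
\]
Taking $v=\id$ identifies $\lambda_1$. By \eqref{eq:gegen} and an integration by parts,
\[
\lambda_\ell-\lambda_1=\frac{K_n}n\int_{-1}^1(1-H_\ell)\,k'\,(1-t^2)^{\frac n2}\dd t\ge0 .
\]
For $p\in[n+2,n+3]$, $k'$ has a positive lower bound and $\lambda_1$ is bounded. The numbers $\int_{-1}^1(1-H_\ell)(1-t^2)^{n/2}\dd t$, $\ell\ge2$, are positive and have a positive limit. This gives the last claim.
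\end{proof}

\subsection{Hyperbolic harmonic extension}
Let $\Hy$ be the unit ball of $\R^{n+1}$ with the metric $4(1-|z|^2)^{-2}|\mathrm dz|^2$. The group $\M$ acts transitively on $\Hy$ by isometries. All gradients, Laplacians, distances and integrals on $\Hy$ are hyperbolic. Set
\[
P(z,x)=\left(\frac{1-|z|^2}{|z-x|^2}\right)^n,\qquad
\mathrm d\nu_z=P(z,\cdot)\dd\sigma,\qquad \Po v(z)=\int v\dd\nu_z .
\]
The $\nu_z$ are probability measures, $\Po v$ is harmonic, and $\Po(v\circ m)=(\Po v)\circ m$ for $m\in\M$. For continuous $v$, $\Po v$ solves the Dirichlet problem with boundary values $v$. See \cite{St}.

Let $e_z(x)\in T_z\Hy$ be the unit vector pointing along the geodesic from $z$ to $x\in\S^n$. In any orthonormal basis of $T_z\Hy$, the map $e_z$ belongs to $\M$. We have $\nabla_zP=nPe_z$, and hence
\begin{equation}\label{eq:grad}
\nabla\Po v(z)=n\int v\otimes e_z\dd\nu_z,\qquad\int e_z\dd\nu_z=0 .
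\end{equation}
If $m_z\in\M$ sends $z$ to $0$, then
\begin{equation}\label{eq:visual}
|x-y|_z:=|m_z(x)-m_z(y)|=|e_z(x)-e_z(y)|=|x-y|\,\big(P(z,x)P(z,y)\big)^{\frac1{2n}} .
\end{equation}

\begin{lemma}\label{la:degree}
Let $u\colon\S^n\to\S^n$ belong to $W^{s,p}$ or to $W^{1,n}$. Then $|\Po u(z)|\to1$ uniformly as $|z|\to1$, and the Brouwer degree of $\Po u$ over any point of the open unit ball is $\deg u$.
\end{lemma}

\begin{proof}
This is clear for smooth $u$. Let $[v]$ be the relevant conformally invariant seminorm and $\osc(v,z)=\int|v-\Po v(z)|\dd\nu_z$. Poincar\'e's inequality gives $\osc(v,0)\le K[v]$, and by invariance the same holds at every $z$. Let $u_k\to u$ be smooth and sphere-valued. For $v=u$ or $v=u_j$,
\[
1-|\Po v(z)|\le\osc(v,z)\le\osc(u_k,z)+K[v-u_k],
\]
and $\osc(u_k,z)\to0$ uniformly as $|z|\to1$. This proves the first claim. It also gives $r<1$ such that $|\Po u|,|\Po u_j|\ge\frac12$ on $\{|z|\ge r\}$ for all large $j$. As $\Po u_j\to\Po u$ uniformly on $\{|z|\le r\}$, the degrees agree.
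\end{proof}

\begin{lemma}\label{la:kernel}
Let $k_R(x,y)$ be the mean of $P(z,x)P(z,y)$ over $\{\dist(0,z)=R\}$. For $x\ne y$,
\[
\sinh^n\!R\;|\partial_Rk_R|\lesssim|x-y|^{-2n},\qquad
\lim_{R\to\infty}\sinh^n\!R\;\partial_Rk_R=-2^{n+1}n\,|x-y|^{-2n}.
\]
\end{lemma}

\begin{proof}
Write $z=ra$ with $a\in\S^n$ and $r=\tanh\frac R2$, and put $P_x=P(ra,x)$. The integrand of $\sinh^n\!R\;\partial_Rk_R$ is
\[
(2r)^n|ra-y|^{-2n}\,\big(P_x\,\partial_R\log P_y+\partial_RP_x\big)\dd\sigma(a).
\]
By symmetry it suffices to consider the hemisphere of points $a$ closer to $x$ than to $y$. There $|ra-y|\ge\frac12|x-y|$. Since $|\partial_RP|\le nP$ and $P_x\dd\sigma(a)$ is a probability measure, the bound follows. As $R\to\infty$, this measure concentrates at $x$, and $\partial_R\log P_y\to-n$ uniformly on the hemisphere. So the first term contributes $-2^nn|x-y|^{-2n}$. The signed measure $\partial_RP_x\dd\sigma(a)$ has total mass zero and is dominated by $nP_x\dd\sigma(a)$, so the second term contributes $0$.
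\end{proof}

Let $(\rho,\omega)$ be geodesic polar coordinates about $0\in\Hy$, and abbreviate
\[
S=\sinh\rho,\qquad C=\cosh\rho .
\]
If $\varphi$ is a spherical harmonic of degree $\ell\geq1$, then $\Po\varphi=f_\ell(\rho)\varphi(\omega)$, where
\begin{equation}\label{eq:ode}
(S^nf_\ell')'=\Lambda_\ell S^{n-2}f_\ell,\qquad f_\ell(\infty)=1,
\end{equation}
and $f_\ell/\rho^\ell$ is smooth, even and positive. In particular $f_\ell'>0$ on $(0,\infty)$. We put $\psi_\ell=f_\ell'/f_\ell$, and write $f=f_1$, $\psi=\psi_1$.

\begin{lemma}\label{la:ode}
For $\rho>0$ and $\ell\ge2$,
\[
Cf'+\frac{nf}S=n(C-Sf),\qquad \psi<\psi_\ell<\frac{\Lambda_\ell}n\psi,\qquad(n-2)\,CS\,\psi<n .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:ode}, $f'+nfC/S$ is constant. Letting $\rho\to\infty$ shows that it equals $n$, which is equivalent to the first claim.

Let $\mathcal R(\phi)=\phi'+\phi^2+n\phi\,C/S$, so that $\mathcal R(\psi_\ell)=\Lambda_\ell S^{-2}$. Suppose that $\phi_1,\phi_2>0$ are $O(1/\rho)$ at $0$ and that $\mathcal R(\phi_1)<\mathcal R(\phi_2)$. Then $h=S^n(\phi_2-\phi_1)$ satisfies $h(0^+)=0$ and $h'+(\phi_1+\phi_2)h>0$. Thus $h'>0$ wherever $h\le0$, which forces $h>0$, that is, $\phi_1<\phi_2$. The second claim now follows from $\mathcal R(\psi)<\mathcal R(\psi_\ell)<\mathcal R(\frac{\Lambda_\ell}n\psi)$. The third is trivial for $n=2$, and for $n\ge3$ it follows from
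\[
\mathcal R\Big(\frac n{(n-2)CS}\Big)>\frac n{n-2}\,\frac{n-1-\tanh^2\rho}{S^2}>\frac n{S^2}=\mathcal R(\psi).\qedhere
\]
\end{proof}

\section{A Schwarz--Pick lemma and the degree}\label{s:schwarz}

This section is valid for all $n\ge2$. The map $\Po\id=f(\rho)\omega$ is a diffeomorphism of $\Hy$ onto the open unit ball. For nonconstant $u\in W^{s,p}(\S^n,\S^n)$ we have $|\Po u|<1$, so we may define the smooth maps
\[
U:=\Po u,\qquad N:=(\Po\id)^{-1}\circ U\colon\Hy\to\Hy .
\]
By Lemma~\ref{la:degree}, $N$ is proper and has degree $\deg u$.

\emph{In this section and the next, $\rho$ and $\omega$ denote the polar coordinates of $N(z)$, viewed as functions of $z$.} Thus $U=f(\rho)\omega$. They are smooth off $\{U=0\}$, which is a null set because $U$ is real analytic. Set
\[
X:=|\nabla\rho|^2,\qquad Y:=\tfrac1nS^2|\nabla\omega|^2 .
\]
For $u=\id$ we have $N=\id$ and $X=Y=1$. From $\omega\cdot\Delta U=0$ we get $\Delta|U|=|U||\nabla\omega|^2$, and therefore
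\begin{equation}\label{eq:div}
\dv\big(\kappa(\rho)\nabla|U|\big)=\kappa'f'X+\frac{n\kappa f}{S^2}\,Y .
\end{equation}
If $\kappa$ is smooth and odd, the field $\kappa\nabla|U|=(\kappa/f)\,U\cdot\nabla U$ is smooth on all of $\Hy$. Define
\[
\alpha=\frac{CSf'}{CSf'+nf},\qquad\beta=\frac f{CSf'+nf},\qquad\theta=\frac{1-(n-1)\alpha}2 .
\]
Then $0<\theta<\frac12$ by the last inequality of Lemma~\ref{la:ode}, and
\begin{equation}\label{eq:exponents}
\alpha+n\beta=1,\qquad2\theta+(n-1)\alpha=1,\qquad\tfrac2n(1-\theta)+(n-1)\beta=1 .
\end{equation}

\begin{lemma}[Schwarz--Pick lemma]\label{la:schwarz}
At every point $z$ with $U(z)\neq0$, the hyperbolic Jacobian $J_N=|\det DN|$ satisfies
\[
J_N\le\theta X+(1-\theta)Y .
\]
If equality holds at one such point with $J_N\ne0$, then $u\in\M$.
\end{lemma}

\begin{proof}
Complete $\tau_0=\omega(z)$ to an orthonormal basis $\tau_0,\dots,\tau_n$ of $\R^{n+1}$. The rows of $DN(z)$ in the corresponding orthonormal frame are $v_0=\nabla\rho$ and $v_i=S\,\nabla(\tau_i\cdot\omega)$, $1\le i\le n$. By the Gram--Schmidt process there is an orthonormal basis $b_0,\dots,b_n$ of $T_z\Hy$ with $v_i\in\operatorname{span}(b_0,\dots,b_i)$ and $\xi_i:=v_i\cdot b_i\ge0$. Then
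\[
J_N=\xi_0\xi_1\cdots\xi_n,\qquad X=\xi_0^2,\qquad Y\ge\frac1n\sum_{i\ge1}\xi_i^2 .
\]
Put $e_i(x)=e_z(x)\cdot b_i$ and
\[
m(x):=\frac{(S+Ce_0(x))\,\tau_0+\sum_{i\ge1}e_i(x)\,\tau_i}{C+Se_0(x)} .
\]
This is $e_z$ followed by a conformal dilation of the sphere and an orthogonal map, so $m\in\M$. By \eqref{eq:grad},
\[
n\int(u\cdot\tau_0)\,e_0\dd\nu_z=f'\xi_0,\qquad n\int(u\cdot\tau_i)\,e_i\dd\nu_z=\frac fS\,\xi_i\quad(i\ge1).
\]
Consequently
\begin{equation}\label{eq:test}
0\le\int(C+Se_0)(1-u\cdot m)\dd\nu_z=C-Sf-\frac1n\Big(Cf'\xi_0+\frac fS\sum_{i\ge1}\xi_i\Big).
\end{equation}
By the identity in Lemma~\ref{la:ode}, this says that $\alpha\xi_0+\beta\sum_{i\ge1}\xi_i\le1$. We now use \eqref{eq:exponents} and apply the weighted arithmetic-geometric mean inequality twice:
\begin{align*}
J_N&=\Big(\xi_0^{2\theta}\prod_{i\ge1}\xi_i^{2(1-\theta)/n}\Big)\Big(\xi_0^\alpha\prod_{i\ge1}\xi_i^\beta\Big)^{n-1}\\
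&\le\big(\theta X+(1-\theta)Y\big)\Big(\alpha\xi_0+\beta\sum_{i\ge1}\xi_i\Big)^{n-1}\le\theta X+(1-\theta)Y .
\end{align*}
If equality holds and $J_N\ne0$, then the integral in \eqref{eq:test} vanishes, because $n\ge2$. Hence $u=m$ almost everywhere.
\end{proof}

\begin{proposition}\label{pr:degree}
Let $w$ be continuous and positive on $(0,\infty)$, with $w(t)=O(t^2)$ at $0$ and $I(w):=\int_\Hy w(\dist(0,\cdot))<\infty$. If $u\in W^{s,p}(\S^n,\S^n)$ has degree $d\ne0$, then
\[
\int_\Hy w(\rho)\,X\ge|d|\,I(w),
\]
and equality implies $u\in\M$.
\end{proposition}

\begin{proof}
Let $\kappa>0$ solve
\[
\frac{\kappa'}\kappa=\frac\theta{1-\theta}\,\frac{nf}{S^2f'}
\]
on $(0,\infty)$. Since $\theta$ is smooth and even with $\theta(0)=\frac1{n+1}$, the right side is $1/\rho$ plus a smooth odd function. Thus $\kappa$ extends to a smooth odd function with $\kappa'(0)>0$. With $j=\kappa'f'/\theta>0$, equation \eqref{eq:div} reads
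\[
\dv(\kappa\nabla|U|)=j\,\big(\theta X+(1-\theta)Y\big).
\]
Test this with $\chi_t(\rho)=\int_{\min(\rho,t)}^tw/(\kappa f')$. This function of $z$ is Lipschitz, and it has compact support because $N$ is proper. We obtain
\[
\int_{\{\rho<t\}}wX=\int_\Hy\chi_t\,j\,\big(\theta X+(1-\theta)Y\big).
\]
Let $t\to\infty$ and put $W=j\chi_\infty>0$, a function of $\rho$ that does not depend on $u$. The case $u=\id$ shows that $I(W)=I(w)$, so $W$ is finite. Monotone convergence, Lemma~\ref{la:schwarz} and the area formula give
\[
\int_\Hy wX=\int_\Hy W(\rho)\big(\theta X+(1-\theta)Y\big)\ge\int_\Hy W(\rho)J_N\ge|d|\,I(W),
\]
since every regular value of $N$ has at least $|d|$ preimages. As $d\neq0$, the set $\{J_N\ne0\}$ has positive measure. So equality implies $u\in\M$ by Lemma~\ref{la:schwarz}.
\end{proof}

\section{Dimensions two and three: Proof of Theorem~\ref{th:main}}\label{s:main}

The link between the energy and Proposition~\ref{pr:degree} is the following identity. For $\ell\ge2$ let
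\[
w_\ell:=f_\ell^2\Big(\psi\,(\psi_\ell-\psi)+\psi_\ell\big(\psi-\tfrac n{\Lambda_\ell}\psi_\ell\big)\Big).
\]
By Lemma~\ref{la:ode} we have $w_\ell>0$. Also $w_\ell=O(\rho^{2\ell-2})$ at $0$.

\begin{proposition}\label{pr:identity}
Let $n\in\{2,3\}$ and $\ell\ge2$, and let $u\in C^\infty(\S^n,\S^n)$ be nonconstant. Set
\[
V=\Po(Z_\ell\circ u),\qquad\widetilde V=(\Po Z_\ell)\circ N=f_\ell(\rho)Z_\ell(\omega).
\]
Then, with $c_n=2^{n-1}n/|\S^n|$,
\[
c_n\iint F_\ell(u(x),u(y))\dd\mu=\int_\Hy w_\ell(\rho)\,X+\int_\Hy|\nabla(\widetilde V-V)|^2 .
\]
\end{proposition}

\begin{proof}
Write $g=f_\ell$, $Z=Z_\ell$ and $\Lambda=\Lambda_\ell$. Constants may depend on $\ell$ and $u$.

\emph{Step 1: a pointwise identity.} Since $|Z|^2=n/\Lambda$ and $Z$ is an isometric immersion,
\[
|\nabla U|^2-|\nabla\widetilde V|^2=\Big(f'^2-\frac n\Lambda g'^2\Big)X+\frac{n(f^2-g^2)}{S^2}\,Y .
\]
Apply \eqref{eq:div} to the smooth odd function $b=f-g^2/f$. The coefficients of $Y$ agree, and
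\[
f'^2-\frac n\Lambda g'^2-b'f'=g^2\Big(2\psi\psi_\ell-\psi^2-\frac n\Lambda\psi_\ell^2\Big)=w_\ell .
\]
Hence $|\nabla U|^2-|\nabla\widetilde V|^2=w_\ell X+\dv(b\nabla|U|)$. Since $V$ is harmonic,
\[
|\nabla\widetilde V|^2=|\nabla V|^2+|\nabla(\widetilde V-V)|^2+2\dv\big((\widetilde V-V)\cdot\nabla V\big).
\]
With the smooth field $T=b\nabla|U|+2(\widetilde V-V)\cdot\nabla V$, we arrive at
\begin{equation}\label{eq:pointwise}
|\nabla U|^2-|\nabla V|^2=w_\ell X+|\nabla(\widetilde V-V)|^2+\dv T .
\end{equation}
We integrate this over $B_R=\{\dist(0,z)<R\}$ and let $R\to\infty$.

\emph{Step 2: the left side.} By \eqref{eq:F},
\[
\Psi(z):=\iint F_\ell(u(x),u(y))\dd\nu_z(x)\dd\nu_z(y)=2(1-|U|^2)-2\Big(\frac n\Lambda-|V|^2\Big).
\]
Thus $|\nabla U|^2-|\nabla V|^2=-\frac14\Delta\Psi$, and
\[
\int_{B_R}\big(|\nabla U|^2-|\nabla V|^2\big)=-\frac{|\S^n|}4\iint F_\ell(u(x),u(y))\,\sinh^n\!R\;\partial_Rk_R\dd\sigma\dd\sigma .
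\]
Here $F_\ell(u(x),u(y))\lesssim|x-y|^4$ is $\mu$-integrable because $n\le3$. By Lemma~\ref{la:kernel} and dominated convergence, the limit is $c_n\iint F_\ell(u(x),u(y))\dd\mu$.

\emph{Step 3: the flux of $T$ tends to zero.} Fix $z$ near the boundary, so that $|U(z)|\geq\frac12$. Let $\omega=\omega(z)$ and $M_k=\int|u-\omega|^k\dd\nu_z$. Then $M_2=2(1-f)$, and $M_2^2\le M_1M_3$. We claim that
\begin{equation}\label{eq:T}
|T(z)|\lesssim M_1M_3 .
\end{equation}
Integrating $\psi_\ell<\frac\Lambda n\psi$ over $(\rho,\infty)$ gives $f^{\Lambda/n}\le g\le1$. Hence $1-g$ and $|b|$ are $\lesssim M_2$. By \eqref{eq:grad},
\[
\big|\nabla|U|\big|=n\Big|\int(u\cdot\omega-1)\,e_z\dd\nu_z\Big|\lesssim M_2 .
\]
This bounds the first term of $T$.

For the second term, extend $\Pi=DZ(\omega)$ linearly to $\R^{n+1}$ by $\Pi\omega=0$, and write
\[
Z(a)=Z(\omega)+\Pi a+r(a),\qquad|r(a)|\lesssim|a-\omega|^2 .
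\]
By \eqref{eq:DZ} we have $\Pi^TZ(\omega)=0$ and
\[
|\Pi^Tr(a)|=|H_\ell(a\cdot\omega)-1|\;|a-(a\cdot\omega)\omega|\lesssim|a-\omega|^3 .
\]
Since $\Pi U(z)=0$, at the point $z$ we have
\[
\widetilde V-V=(g-1)Z(\omega)-\int r(u)\dd\nu_z,\qquad
\nabla V=n\int\big(\Pi(u-\omega)+r(u)\big)\otimes e_z\dd\nu_z .
\]
So $|\widetilde V-V|\lesssim M_2$ and $|\Pi^T(\widetilde V-V)|\lesssim M_3$. It follows that $|(\widetilde V-V)\cdot\nabla V|\lesssim M_3M_1+M_2^2$, which proves \eqref{eq:T}.

Let $h=1-|z|$ and $x_0=z/|z|$. From $P(z,x)\lesssim h^n(h+|x-x_0|)^{-2n}$ we get, for $n\in\{2,3\}$,
\[
\int|x-x_0|\dd\nu_z\lesssim h,\qquad\int|x-x_0|^3\dd\nu_z\lesssim h^n\log\frac2h .
\]
As $u$ is Lipschitz, $|\omega-u(x_0)|\le2|U(z)-u(x_0)|\lesssim h$. Therefore $M_1\lesssim h$ and $M_3\lesssim h^n\log\frac2h$. The sphere $\partial B_R$ through $z$ has area $\lesssim h^{-n}$, so the flux of $T$ through it is $O(h\log\frac2h)$. The remaining terms on the right of \eqref{eq:pointwise} are nonnegative, and monotone convergence completes the proof.
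\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main} and Corollary~\ref{co:main}]
The value of $E_p(\id)$ is a Beta integral, and the case $d=0$ is trivial. For $u=\id$ we have $\widetilde V=V$ and $X=1$, so Proposition~\ref{pr:identity} gives
\[
I(w_\ell)=c_n\iint F_\ell(x,y)\dd\mu<\infty .
\]
Let $u\in W^{s,p}(\S^n,\S^n)$ have degree $d\ne0$. If $u$ is smooth, Lemma~\ref{la:expansion} and Proposition~\ref{pr:identity} yield
\begin{equation}\label{eq:lower}
c_nE_p(u)\ge\sum_{\ell\ge2}\gamma_{p,\ell}\int_\Hy w_\ell(\rho)\,X .
\end{equation}
In general take smooth $u_k\to u$. Then $\Po u_k\to U$ in $C^1_{\rm loc}(\Hy)$, so the integrands converge off $\{U=0\}$, and \eqref{eq:lower} follows from Fatou's lemma. By Proposition~\ref{pr:degree},
\[
c_nE_p(u)\ge|d|\sum_{\ell\ge2}\gamma_{p,\ell}\,I(w_\ell)=|d|\,c_nE_p(\id).
\]
Equality forces equality in Proposition~\ref{pr:degree} for every $\ell$ with $\gamma_{p,\ell}>0$, so $u\in\M$. Conversely, M\"obius maps give equality by invariance. The corollary follows from the theorem and Lemma~\ref{la:glue}.
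\end{proof}

\section{Degree one in all dimensions: Proof of Theorem~\ref{th:stab}}\label{s:stab}

\begin{proof}[Proof of Theorem~\ref{th:stab}]
By Lemma~\ref{la:degree}, $\Po u$ has a zero. After precomposing with a M\"obius map we may assume $\int u\dd\sigma=0$. Since $|u|=1$, Lemma~\ref{la:gap} gives $\Q(u)\ge\lambda_1=\Q(\id)$. Put $\delta=E_p(u)-E_p(\id)$.

Let $q=\frac p2>1$. For $t\ge0$ we have $t^q-1-q(t-1)\gtrsim\min(|t-1|,|t-1|^2)$. Hence, for some $c>0$ and all $a,b\in[0,4]$,
\[
a^q\ge b^q+qb^{q-1}(a-b)+c\,b^{q-1}(a-b)^2 .
\]
Take $a=|u(x)-u(y)|^2$ and $b=|x-y|^2$, and integrate against $\mu$. The linear term gives $q(\Q(u)-\Q(\id))\ge0$. The kernel $|x-y|^{p-2-2n}$ has a positive lower bound, so
\begin{equation}\label{eq:gram}
\iint\big(u(x)\cdot u(y)-x\cdot y\big)^2\dd\sigma\dd\sigma\lesssim\delta .
\end{equation}
Let $A=(n+1)\int u(x)x^T\dd\sigma$. Then
\[
A^Tu(x)-x=(n+1)\int\big(u(x)\cdot u(y)-x\cdot y\big)\,y\dd\sigma(y),
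\]
so $\|A^Tu-\id\|_{L^2}^2\lesssim\delta$ by \eqref{eq:gram}. Multiplying by $(n+1)x^T$ and integrating gives $|A^TA-I|^2\lesssim\delta$. By the polar decomposition there is an orthogonal $O$ with $|A-O|^2\lesssim\delta$. Replacing $u$ by $O^Tu$, we find that $v=u-\id$ satisfies $\|v\|_{L^2}^2\lesssim\delta$. In particular $\delta=0$ implies $u\in\M$.

Since $p\ge2$, vectors satisfy the uniform convexity inequality
\[
|\xi+\eta|^p\ge|\xi|^p+p|\xi|^{p-2}\xi\cdot\eta+c|\eta|^p .
\]
Take $\xi=x-y$ and $\eta=v(x)-v(y)$, and integrate against $\mu$. By Lemma~\ref{la:gap} and $2x\cdot v=-|v|^2$,
\[
\delta\ge p\lambda_1\int x\cdot v\dd\sigma+cE_p(v)=-\frac{p\lambda_1}2\|v\|_{L^2(\sigma)}^2+cE_p(v).
\]
Thus $E_p(v)\lesssim\delta$, which is the assertion.
\end{proof}

\section{Higher degrees in higher dimensions: Proof of Theorem~\ref{th:high}}\label{s:high}

Throughout this section $n\ge4$ and $d\ge2$ are fixed, and constants depend only on $n$ and $d$. We show that, for $p$ near $n$, a map of low energy splits into $d$ distant bubbles. We then show that distant bubbles repel each other for the exponent $p+2$. The first lemma connects the two exponents.

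\begin{lemma}[Minimum principle]\label{la:minimum}
Let $u\in W^{s,p}(\S^n,\S^n)$ have degree $d$ and $E_p(u)\le dE_p(\id)$. Then there is a map $v$ of degree $d$ with
\[
E_p(v)\le dE_p(\id)\qquad\text{and}\qquad E_{p+2}(v)\le dE_{p+2}(\id).
\]
\end{lemma}

\begin{proof}
For $\zeta\in\Hy$ choose $m_\zeta$ of degree one, and let $\E_p(\zeta)=E_p(m_\zeta\circ u)/E_p(\id)$. By \eqref{eq:visual}, the function $\phi(\zeta)=\log|a-b|_\zeta$ satisfies
\[
\Delta\phi=-n,\qquad|\nabla\phi|^2=\tfrac14|e_\zeta(a)+e_\zeta(b)|^2=1-\tfrac14|a-b|_\zeta^2 .
\]
Hence $\Delta|a-b|_\zeta^p=p(p-n)|a-b|_\zeta^p-\frac{p^2}4|a-b|_\zeta^{p+2}$. Since $\frac{p^2}4E_{p+2}(\id)=p(p-n)E_p(\id)$, differentiation under the integral gives
\begin{equation}\label{eq:laplace}
\Delta\E_p=p(p-n)(\E_p-\E_{p+2}).
\end{equation}
If $\inf\E_p=d$, then $\zeta=0$ is a minimum point, and $v=u$ works by \eqref{eq:laplace}. Otherwise choose $\zeta_0$ with $\E_p(\zeta_0)<d$. For $\eta>0$ let $\zeta$ minimize $\E_p+\eta\log\cosh\dist(\cdot,\zeta_0)$. Then $\E_p(\zeta)\le\E_p(\zeta_0)$ and $\Delta\E_p(\zeta)\ge-(n+1)\eta$. For small $\eta$, \eqref{eq:laplace} gives $\E_{p+2}(\zeta)\le d$. Take $v=m_\zeta\circ u$.
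\end{proof}

For the next lemma we use two known results.
\begin{itemize}
\item[(a)] \cite[Theorem 4]{BBM01} Let $\Omega\subset\R^n$ be a ball, and let $\varrho_k$ be radial nonincreasing probability densities concentrating at $0$. Suppose that $v_k$ is bounded in $L^n(\Omega)$ and that $\iint_{\Omega\times\Omega}|v_k(x)-v_k(y)|^n|x-y|^{-n}\varrho_k(x-y)$ is bounded. Then a subsequence converges in $L^n(\Omega)$ to a function in $W^{1,n}(\Omega)$.
\item[(b)] (Liouville's theorem, \cite[Chapter 5]{IM}; see \cite{GHP} for continuity.) If $n\ge3$ and a nonconstant $v\in W^{1,n}(\S^n,\S^n)$ satisfies $(|Dv|^2/n)^{n/2}=\det Dv$ almost everywhere, then $v\in\M$ and $\deg v=1$.
\end{itemize}

\begin{lemma}[Splitting]\label{la:split}
For every $L>0$ there is $\eps>0$ with the following property. If $n<p<n+\eps$, $\deg u=d$ and $E_p(u)\le dE_p(\id)$, then $\Po u$ has $d$ zeros at mutual distances at least $L$.
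\end{lemma}

\begin{proof}
Suppose that $u_k$ are counterexamples with exponents $p_k\downarrow n$. The zeros of $\Po u_k$ are covered by at most $d-1$ balls of radius $L$ centered at zeros. After passing to a subsequence, there are $J<d$, a radius $R_0$, and zeros $z_k^1,\dots,z_k^J$ whose mutual distances tend to infinity, such that the balls $B_{R_0}(z_k^j)$ contain all zeros. Choose $m_k^j\in\M$ of degree one with $m_k^j(0)=z_k^j$, and set $v_k^j=u_k\circ m_k^j$. These maps have mean zero.

The probability measures $\mathrm d\pi_k=|x-y|^{p_k}\dd\mu/E_{p_k}(\id)$ are rotation invariant and concentrate on the diagonal. For $\Omega\subset\S^n$, the inequality $t^n\le t^{p_k}+1-n/p_k$ gives
\begin{equation}\label{eq:local}
\iint_{\Omega^2}\frac{|v_k^j(x)-v_k^j(y)|^n}{|x-y|^n}\dd\pi_k
\le\frac1{E_{p_k}(\id)}\iint_{m_k^j(\Omega)^2}|u_k(x)-u_k(y)|^{p_k}\dd\mu+o(1).
\end{equation}
By (a), applied in charts, we may assume that $v_k^j\to v^j\in W^{1,n}(\S^n,\S^n)$ in $L^n$. Each $v^j$ has mean zero and hence is nonconstant. Moreover $\Po v_k^j\to\Po v^j$ locally uniformly. Choose $R>R_0$ such that $B_R(0)$ contains the zeros of every $\Po v^j$. Lemma~\ref{la:degree} and the additivity of the degree over the disjoint balls $B_R(z_k^j)$ give
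\begin{equation}\label{eq:sumdeg}
\sum_{j=1}^J\deg v^j=d .
\end{equation}

For open $\Omega$, the lower limit of the left side of \eqref{eq:local} is at least $\int_\Omega(|Dv^j|^2/n)^{n/2}\dd\sigma$. To see this, mollify $v_k^j$ by a fixed smooth average over rotations near the identity. By Jensen's inequality this does not increase the integral, once $\Omega$ is slightly shrunk. The mollified maps converge in $C^2$ to the mollification $\tilde v$ of $v^j$. The limiting integrand is therefore the mean of $|D\tilde v\,e|^n$ over unit tangent vectors $e$, which is at least $(|D\tilde v|^2/n)^{n/2}$. Now remove the mollification.

We may assume that, for $i\ne j$, the points $(m_k^j)^{-1}(z_k^i)$ converge to some $a_{ij}\in\S^n$. Let $\Omega_j\Subset\S^n\setminus\{a_{ij}:i\ne j\}$ be open. On $m_k^j(\Omega_j)$ the ratio $P(z_k^i,\cdot)/P(z_k^j,\cdot)$ tends to $0$ uniformly. So the sets $m_k^j(\Omega_j)$ are pairwise disjoint for large $k$. Sum \eqref{eq:local} over $j$, let $k\to\infty$, and let the $\Omega_j$ increase. With \eqref{eq:sumdeg} this gives
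\[
d\ge\sum_j\int\Big(\frac{|Dv^j|^2}n\Big)^{n/2}\dd\sigma\ge\sum_j\int\det Dv^j\dd\sigma=d .
\]
By (b), each $v^j$ has degree one. This contradicts \eqref{eq:sumdeg}, since $J<d$.
\end{proof}

\begin{lemma}[Repulsion]\label{la:repel}
There is $L>0$ with the following property. If $n+2\le p\le n+3$, $u\in W^{s,p}(\S^n,\S^n)$, and $\Po u$ has zeros $z_1,\dots,z_d$ at mutual distances at least $L$, then $E_p(u)>dE_p(\id)$.
\end{lemma}

\begin{proof}
\emph{Step 1: convexity at $d$ centers.} Let $r_j=|x-y|_{z_j}$ and $b=\sum_jr_j^{p-2}$. By Young's inequality,
\begin{equation}\label{eq:young}
|u(x)-u(y)|^p\ge\tfrac p2\,b\,|u(x)-u(y)|^2-\big(\tfrac p2-1\big)b^{\frac p{p-2}} .
\end{equation}
Expanding around the largest $r_j$ and using $p>4$, we get
\[
b^{\frac p{p-2}}\le\sum_jr_j^p+K\sum_{i<j}\min\big(r_i^{p-2}r_j^2,\;r_i^2r_j^{p-2}\big).
\]
Let $I_{ij}$ be the $\mu$-integral of the last minimum. The map $u\circ m_{z_j}^{-1}$ has mean zero, so it equals $A_jx+v_j(x)$, where $A_j$ is a bounded matrix and $v_j$ contains only harmonics of degree at least $2$. By Lemma~\ref{la:gap},
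\[
\iint r_j^{p-2}|u(x)-u(y)|^2\dd\mu=\Q(u\circ m_{z_j}^{-1})\ge E_p(\id)+c\,\Q(v_j).
\]
Also $\iint r_j^p\dd\mu=E_p(\id)$. Integrating \eqref{eq:young} therefore gives, with new constants,
\begin{equation}\label{eq:gainloss}
E_p(u)-dE_p(\id)\ge c\sum_j\Q(v_j)-K\sum_{i<j}I_{ij} .
\end{equation}

\emph{Step 2: the loss.} Consider a pair, say $z_1,z_2$, and let $\delta=e^{-\dist(z_1,z_2)/2}$. Use half-space coordinates in which $z_1=(0,1/\delta)$ and $z_2=(0,\delta)$. With $\Sigma(x)=(2x,1-|x|^2)/(1+|x|^2)$ for $x\in\R^n$, we may take
\[
m_{z_1}(x)=\Sigma(\delta x),\qquad m_{z_2}(x)=\Sigma(\delta x/|x|^2).
\]
Thus $r_1\le2\delta|x-y|$ and $r_2\le2\delta|x-y|/(|x||y|)$. Substituting $y=|x|y'$ and integrating in $x$, we find, for a unit vector $e$,
\begin{align*}
I_{12}&\le(2\delta)^p\iint|x-y|^{p-2n}\min\big((|x||y|)^{-2},(|x||y|)^{2-p}\big)\dd x\dd y\\
&=(2\delta)^p\,\frac{2|\S^{n-1}|}{p-4}\int_{\R^n}|e-y'|^{p-2n}|y'|^{-p/2}\dd y'\lesssim\delta^p,
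\end{align*}
because $n+2\le p\le2n-1$.

\emph{Step 3: the gain.} Let $z_1,z_2$ be the closest pair, and suppose that $E_p(u)\le dE_p(\id)$. By \eqref{eq:gainloss} and Step 2,
\begin{equation}\label{eq:small}
\Q(v_1)+\Q(v_2)\lesssim\delta^p .
\end{equation}
We derive a contradiction as $\delta\to0$. Since $|u|=1$, we have $\big\||A_1x|-1\big\|_{L^2}\le\|v_1\|_{L^2}\to0$. So $A_1$ approaches the orthogonal group.

Let $\Omega=\{\frac12<|x|<2\}$, and let $\|\cdot\|_*$ denote the norm of $L^2(\Omega)$ modulo constants. For $x\in\Omega$ and $4<|y|<1/\delta$, the distance $r_1$ is comparable to $\delta|y|$. Keeping only these pairs in $\Q(v_1)$, and using $p-2-2n\ge-n$, we get
\[
\Q(v_1)\gtrsim\delta^{p-2}\,\|v_1\circ m_{z_1}\|_*^2\int_{4<|y|<1/\delta}|y|^{p-2-2n}\dd y
\gtrsim\delta^{p-2}\log\tfrac1\delta\;\|v_1\circ m_{z_1}\|_*^2 .
\]
The inversion $x\mapsto x/|x|^2$ preserves $\Omega$, so the same estimate holds for $v_2$. By \eqref{eq:small},
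\[
\|u-A_1\Sigma(\delta x)\|_*+\|u-A_2\Sigma(\delta x/|x|^2)\|_*=o(\delta).
\]
On $\Omega$ we have $\Sigma(\delta x)=\Sigma(0)+2\delta(x,0)+O(\delta^2)$. Hence
\[
\big\|A_1(x,0)-A_2(x,0)/|x|^2\big\|_*\to0 .
\]
The functions $1$, $x_i$ and $x_i/|x|^2$ are linearly independent on $\Omega$. So the restriction of $A_1$ to $\R^n\times\{0\}$ tends to zero, which is impossible for a nearly orthogonal matrix.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:high}]
By a reflection of the target we may assume $d\ge2$. Take $L$ from Lemma~\ref{la:repel} and then $\eps\le1$ from Lemma~\ref{la:split}. Let $n<p<n+\eps$, and suppose that some $u$ of degree $d$ satisfies $E_p(u)\le dE_p(\id)$. Let $v$ be given by Lemma~\ref{la:minimum}. By Lemma~\ref{la:split}, $\Po v$ has $d$ zeros at mutual distances at least $L$. Lemma~\ref{la:repel}, with exponent $p+2$, gives $E_{p+2}(v)>dE_{p+2}(\id)$, contrary to the choice of $v$. Hence $E_p(u)>dE_p(\id)$ for every $u$ of degree $d$, and Lemma~\ref{la:glue} completes the proof.
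\end{proof}

\end{document}
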